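\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{On the multicolor Ramsey number of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The best known upper bound on the $k$--color Ramsey number of the hypercube $Q_n$ for $k\geq3$
is $r_k(Q_n)=O((2k)^n)$, due to Conlon, Fox and Sudakov.
We show that $r_k(Q_n)\leq C^nk^{14n/15}$ for a universal constant $C$.
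For large $k$ this is exponentially smaller than $k^n$, the order below which
$n$ typical vertices of a randomly colored complete graph have no common neighbor in any color.
We also show that $r_k(Q_n)\leq k^{n+o(n)}$ for every fixed $k\geq 3$.
Both bounds follow from density theorems for a single color.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $H$, let $r_k(H)$ be the least $N$ for which every $k$--coloring of the edges of $K_N$
has a monochromatic copy of $H$. Let $Q_n$ be the graph on $\{0,1\}^n$ in which two vectors are adjacent
when they differ in one coordinate. Burr and Erd\H os \cite{BE} asked whether $r_2(Q_n)=O(2^n)$.
After the work of Graham, R\"odl and Ruci\'nski \cite{GRR}, Shi \cite{Shi}, and Fox and Sudakov \cite{FS09},
the bound $O(4^n)$ was reached by Conlon, Fox and Sudakov \cite{CFS}.
Tikhomirov \cite{Tik} lowered the base of the exponential below $4$, and a recent preprint of OpenAI \cite{OAI}
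answers the question affirmatively.

The proof in \cite{OAI} makes use of both colors. To our knowledge, the best bound for $k\geq 3$
still comes from the following density theorem.
\begin{theorem*}[{\cite[Theorem~4.7]{CFS}}]
A bipartite graph of density $p$ whose parts have size at least $16d^{1/d}p^{-d}m$ contains every
$m$--vertex bipartite graph of maximum degree $d\geq2$.
\end{theorem*}
Together with a random coloring, it gives
$$
k^{n/2-1}\leq r_k(Q_n)=O\big((2k)^n\big).
$$
In particular $r_k(Q_n)$ is not linear in $2^n$ once $k\geq5$, and the problem becomes that of finding
the base of the exponential.

The theorem is proved by dependent random choice (see the survey \cite{FS11}). One embeds the even vertices of the cube,
and then sends every odd vertex to an unused common neighbor of $n$ vertices already placed.
The two factors in the resulting bound $p^{-n}\cdot 2^n$ have different sources.
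\begin{itemize}
\item[\bf(I)] In a random bipartite graph of density $p$ with parts of size $N$, a set of $n$ vertices has
$p^nN$ common neighbors on average. If $N$ is much smaller than $p^{-n}$, then in a typical copy of the cube a typical vertex is
the \emph{only} common neighbor of its neighbors, so there is nothing to choose from.
\item[\bf(II)] Common neighborhoods of different $n$--tuples may nearly coincide. The greedy step is safe
only when each of them has size of order $2^n$. An example in \cite{Tik} shows that this is a real obstruction
to the method.
\end{itemize}
Obstacle {\bf(II)} is the subject of \cite{Tik}. Obstacle {\bf(I)} costs no exponential factor for two colors, where $p^{-n}$
is the order of the cube, but it is the dominant one for many colors.
Our main result shows that it can be passed by an exponential factor.

\begin{theorem}\label{thm:main}
There are universal constants $n_0,C$ with the following property.
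Let $n\geq n_0$ and $p\in(0,1]$. Then every bipartite graph of density at least $p$
with at least $C^np^{-14n/15}$ vertices in each part contains $Q_n$.
\end{theorem}

The constant $C$ is large, so Theorem~\ref{thm:main} is useful only for small $p$.
Our second result removes obstacle {\bf(II)}, up to a subexponential factor,
at all the densities that arise for three or more colors.

\begin{theorem}\label{thm:second}
Let $p\in(0,1/3]$ and $\varepsilon>0$, and let $n$ be sufficiently large in terms of $p$ and $\varepsilon$.
Then every bipartite graph of density at least $p$
with at least $p^{-(1+\varepsilon)n}$ vertices in each part contains $Q_n$.
\end{theorem}

In a $k$--coloring of $K_{2N}$, some color has density at least $1/k$ between two fixed halves of the vertex set.
Hence we obtain

\begin{cor}\label{cor:ramsey}
There are universal constants $n_0,C$ such that
$$
r_k(Q_n)\leq C^nk^{14n/15}\qquad\mbox{for all $k\geq 2$ and $n\geq n_0$.}
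$$
Further, $r_k(Q_n)\leq k^{n+o(n)}$ for every fixed $k\geq 3$.
\end{cor}

Thus the base drops from $2k$ to $\min(k,Ck^{14/15})$. For three colors it drops from $6$ to $3$.

\begin{Remark}
We do not determine the base, for which the lower bound remains $\max(2,\sqrt k)$.
Nor do we improve on \cite{OAI} for two colors.
\end{Remark}

\begin{Remark}
The closest earlier work on obstacle {\bf(I)} is that of Janzer and Sudakov \cite{JS}. They proved, for fixed $n\geq3$,
the Tur\'an-type bound
$$
\operatorname{ex}(N,Q_n)=O_n\Big(N^{2-\frac1{n-1}+\frac1{(n-1)2^{n-1}}}\Big),
$$
which replaces the exponent $n$ of $1/p$ by roughly $n-1$.
Theorem~\ref{thm:main} is uniform in $p$, and gives $\operatorname{ex}(N,Q_n)=O(N^{2-15/(14n)})$ for $n\geq n_0$,
with an absolute implied constant.
\end{Remark}

Let us describe the proof of Theorem~\ref{thm:main}. We put $r=n/3$ and $b=2n/3$, and split
$Q_n=Q_b\,\square\,Q_r$ into $2^b$ parallel faces of dimension $r$. We apply dependent random choice to whole faces.
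Suppose that the faces indexed by the even vertices of $Q_b$ have been embedded. Each remaining face
has $b$ outer edges and $r/2$ inner edges per vertex, so one expects about
$(Np^{5n/6})^{2^r}$ ways to complete it. This number is large even when $p^nN$ is tiny.

A large number of completions is not enough. They might all agree at a single vertex of the face,
and we could not then keep the embedding injective. Counting alone cannot detect such an event.
We therefore use the reflection symmetries of $Q_r$, following Hatami \cite{Hat}, Conlon and Lee \cite{CL},
and Janzer and Sudakov \cite{JS}. They bound the probability that three completions agree at one vertex
by a power of the probability that they agree on an entire parity class.
In \cite{JS} the reflections act on the whole cube, where maps that collapse a parity class become dominant
as soon as $N$ is much smaller than $p^{-(n-1)}$. Here they act only within a face.
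A completion that collapses a parity class still has to pay for its edges to the $b$ neighboring faces,
and this makes it rare. To turn this into an estimate, we need the number of choices for the neighboring faces to cancel
almost exactly. We achieve that by passing to a subgraph in which random faces satisfy
an inequality of Brascamp--Lieb type.

For Theorem~\ref{thm:second}, we partition the odd vertices of the cube into cells of size at most $2^{\delta n}$
in such a way that every even vertex has its neighbors in at most $n^{0.6}$ cells.
Each cell then runs its own dependent random choice. This costs the even vertices only a subexponential factor,
and it spreads the common neighborhoods over the host graph.
The analysis uses the posterior distribution of a hidden tuple, an idea which we take from \cite{OAI}.

The paper is organized as follows. Section~\ref{s:not} contains notation and the inequalities that we quote.
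Section~\ref{s:drc} contains two applications of dependent random choice.
Sections~\ref{s:refl} and~\ref{s:stable} deal with random homomorphisms of a face, and
Theorem~\ref{thm:main} is proved in Section~\ref{s:faces}.
Theorem~\ref{thm:second} is proved in Section~\ref{s:cells}.

\section{Notation and preliminaries}\label{s:not}

Throughout, $G$ is a bipartite graph with parts $A,B$ and of density at least $p$, and $\lambda:=1/p$.
By passing to suitable subsets, we may always assume that $|A|=|B|=N$, where $N$ is the least integer allowed by the
statement being proved.
If $\tau$ is a sequence of vertices from one part, then $\CN(\tau)$ is the set of their common neighbors in the other part.
For a non-empty subset $X$ of one part and a sequence $\tau$ of vertices from the other part, we put
$$
d_X(\tau):=\frac{|X\cap\CN(\tau)|}{|X|}.
$$

A vertex of a cube is even or odd according to the parity of its coordinate sum.
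We write $\Ev$ and $\Od$ for the two parity classes of $Q_r$, and $M:=2^{r-1}$ for their common size, so $Q_r$ has $rM$ edges.
For non-empty subsets $X,Y$ of opposite parts of $G$, let $\Hom(X,Y)$ be the set of homomorphisms $Q_r\to G$ mapping $\Ev$ into $X$
and $\Od$ into $Y$. Its cardinality $h(X,Y)$ is symmetric in $X$ and $Y$. Define $q_r(X,Y)\in[0,1]$ by
$$
h(X,Y)=\big(|X|\,|Y|\,q_r(X,Y)^r\big)^M.
$$
Thus $q_1(X,Y)$ is the edge density between $X$ and $Y$.

We need Hatami's theorem that hypercubes are weakly norming, in its H\"older form.

\begin{theorem}[\cite{Hat}]\label{thm:hatami}
Let $U,V$ be finite sets, and let $W_e:U\times V\to[0,\infty)$ be given for every edge $e$ of $Q_r$. Then
$$
\sum_f\prod_{e=uv}W_e(f(u),f(v))\leq\prod_e\Big(\sum_f\prod_{uv}W_e(f(u),f(v))\Big)^{1/(rM)}.
$$
Here $f$ runs over all maps with $f(\Ev)\subset U$ and $f(\Od)\subset V$, and $uv$ runs over all edges of $Q_r$, with $u\in\Ev$.
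\end{theorem}

Apply this to $Q_{r+1}$, taking for $W_e$ the adjacency function on the edges of one facet and the constant $1$ on all other edges.
After normalization we get
\begin{equation}\label{eq:mono}
q_r(X,Y)\leq q_{r+1}(X,Y)\qquad (r\geq 1).
\end{equation}
In particular, $q_r(A,B)\geq p$.

We also use Chernoff's inequality and the following generalization of H\"older's inequality.

\begin{lemma}[Finner \cite{Fin}]\label{lem:finner}
Let $F_1,\dots,F_m$ be non-negative functions of finitely many independent random variables.
If at most $r$ of the functions depend on any one variable, then
$\Exp\prod_iF_i\leq\prod_i(\Exp F_i^r)^{1/r}$.
\end{lemma}

\section{Dependent random choice}\label{s:drc}

The first lemma is the standard embedding argument (compare \cite{FS09,FS11}),
stated as a property of graphs that contain no cube.

\begin{lemma}\label{lem:degrees}
Let $n\geq2$, $N\leq\lambda^n$ and $\kappa:=16^n\lambda$, and suppose that $G$ contains no $Q_n$.
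Then every subset $X$ of one part with $|X|\geq\kappa$ satisfies
$$
\sum_z d_X(z)^n\leq\kappa,
$$
where the sum is over the other part.
\end{lemma}
\begin{proof}
Suppose that the sum exceeds $\kappa$. The vertices with $d_X(z)<p$ contribute at most $Np^n\leq1$,
so the others contribute at least $\kappa/2$.
Call a tuple in $X^n$ \emph{poor} if it has fewer than $2^n$ common neighbors, and let $\phi(z)$ be the proportion
of poor tuples in $(X\cap\CN(z))^n$. For a uniformly random $\tau\in X^n$,
$$
\sum_zd_X(z)^n\phi(z)=\Exp\big[\,|\CN(\tau)|\,{\bf 1}_{\{\tau\text{ is poor}\}}\big]\leq2^n.
$$
Hence some $z$ has $d_X(z)\geq p$ and $\phi(z)\leq2^{n+1}/\kappa\leq2\cdot8^{-n}$.

Map the even vertices of $Q_n$ independently and uniformly into $X\cap\CN(z)$, a set of size at least $16^n$.
With probability at least $1-4^n16^{-n}-2^{n+1}8^{-n}>0$, the map is injective and no odd vertex
has its neighbors mapped to a poor tuple. The odd vertices can then be embedded greedily, a contradiction.
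\end{proof}

The second lemma is used only in Section~\ref{s:cells}.

\begin{lemma}\label{lem:tuples}
Fix $p\in(0,1)$ and $\varepsilon\in(0,1)$, let $n$ be large, and put $K:=\lfloor n^{0.6}\rfloor$ and $T:=\lceil n^{0.3}\rceil$.
There is a set $W\subset B$ with $|W|\geq\lambda^{-o(n)}N$ such that independent uniform tuples
$y_1,\dots,y_K\in W^T$ satisfy
\begin{equation}\label{eq:sound}
d_A(y_1,\dots,y_K)\geq p^{2KT}\quad\mbox{and}\quad d_A(y_1,\dots,y_K)\geq p^{(1+\varepsilon)T}\,d_A(y_2,\dots,y_K)
\end{equation}
with probability at least $1-8^{-n}$.
\end{lemma}
\begin{proof}
Let $W$ be the common neighborhood of $S:=\lceil n^{0.8}\rceil$ independent uniform vertices of $A$, and put $w:=|W|/N$.
By convexity, $\Exp\,w^j\geq p^{Sj}$ for every $j\geq1$.
Let $\psi(W)$ be the probability that \eqref{eq:sound} fails (with $\psi(\emptyset):=0$).
If $y=(y_1,\dots,y_K)$ is uniform in $B^{KT}$, then
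\begin{align*}
\Exp\,[w^{KT}\psi(W)]&=\Exp\big[d_A(y)^S\,{\bf 1}_{\{\text{\eqref{eq:sound} fails}\}}\big]\\
&\leq p^{2KTS}+p^{(1+\varepsilon)TS}\,\Exp\,w^{(K-1)T}
\leq2p^{\varepsilon TS}\,\Exp\,w^{KT}.
\end{align*}
The last step uses $\Exp\,w^{KT}\geq\Exp\,w^{(K-1)T}\,\Exp\,w^T$.
Now reweight the distribution of $W$ in proportion to $w^{KT}$. Under the new distribution,
$\psi(W)$ has mean at most $2p^{\varepsilon TS}=o(8^{-n})$, and the event $\{w<p^S/2\}$ has probability at most $2^{-KT}$.
So a suitable $W$ exists.
\end{proof}

\section{Reflections}\label{s:refl}

In this section $\Gamma$ is a finite bipartite graph with parts $U,V$ and at least one edge, and $f$ is a uniformly random
homomorphism $Q_r\to\Gamma$ with $f(\Ev)\subset U$. We bound the probabilities of two kinds of local events
by those of events on the whole class $\Ev$. By symmetry, the same bounds hold for $\Od$.

\begin{lemma}\label{lem:one}
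For every $U'\subset U$ and $v\in\Ev$,
$$
\Prob\{f(v)\in U'\}\leq\Prob\{f(\Ev)\subset U'\}^{1/M}.
$$
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:hatami}, with the adjacency function of $\Gamma[U',V]$ on the $r$ edges at $v$
and that of $\Gamma$ on all other edges.
\end{proof}

The next lemma is a version of the reflection argument of Janzer and Sudakov \cite{JS}, which builds on \cite{CL}.
We include a proof, since we need it for an arbitrary function of $f$.

\begin{lemma}\label{lem:two}
Let $r\geq3$ be odd, and let $\varphi$ be any function on $U$. For all distinct $u,v\in\Ev$,
$$
\Prob\{\varphi(f(u))=\varphi(f(v))\}\leq\Prob\{\varphi\circ f\mbox{ is constant on }\Ev\}^{1/M}.
$$
\end{lemma}
\begin{proof}
For a non-empty $S\subset\Ev$, let $P(S)>0$ be the probability that $\varphi\circ f$ is constant on $S$.
Let $\gamma$ be the maximum of $P(S)^{1/(|S|-1)}$ over all $S$ with $|S|\geq2$, and call such a set \emph{extremal} if it attains the maximum.
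It suffices to show that $\Ev$ is extremal, since then $P(\{u,v\})\leq\gamma\leq P(\Ev)^{1/M}$.

A \emph{mirror} is a subset of $\{0,1\}^r$ of the form $\{x_i=x_j\}$ or $\{x_i\neq x_j\}$, where $i\neq j$.
Its complement splits, according to the value of $x_i$, into two \emph{halves} $H,H'$ with no edges between them.
The halves are exchanged by a parity-preserving automorphism of $Q_r$ which fixes the mirror pointwise.
Let $S^H$ be obtained from $S$ by replacing $S\cap H'$ with the mirror image of $S\cap H$.
Conditioned on the values of $f$ on the mirror, its restrictions to the two halves are independent and, up to the reflection,
identically distributed. Hence, if $S$ meets the mirror, the Cauchy--Schwarz inequality gives
$$
P(S)^2\leq P(S^H)\,P(S^{H'})\leq\gamma^{|S^H|-1}\gamma^{|S^{H'}|-1}=\gamma^{2(|S|-1)}.
$$
So if $S$ is extremal and meets the mirror, and $|S^H|\geq2$, then $S^H$ is extremal.

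Take an extremal set $S$ and distinct $s,s'\in S$. As $r$ is odd, $s$ and $s'$ agree in some coordinate and differ in another.
So some mirror contains $s$ and has $s'$ in one of its halves $H$. The extremal set $S^H$ then contains two vertices at distance two.
Applying an automorphism, we find an extremal set containing $0$ and $e_1+e_2$.

Order $\Ev$ by the value of $\sum_i2^ix_i$, so that its first three elements are $0$, $e_1+e_2$ and $e_1+e_3$.
Choose an extremal set $S$ containing the longest possible initial segment, and suppose that $w$ is the first vertex of $\Ev\setminus S$.
If $w_i=0$ and $w_{i+1}=1$ for some $i$, take the mirror $\{x_i=x_{i+1}\}$, which contains $0$, and the half $H=\{x_i=1,\,x_{i+1}=0\}$.
Otherwise $w=e_1+\dots+e_j$ with $j\geq4$. In that case take the mirror $\{x_1\neq x_2\}$, which contains $e_1+e_3\in S$,
and the half $H=\{x_1=x_2=0\}$.
In both cases $w\in H'$, and every vertex of $H\cap\Ev$ precedes its mirror image. Thus the extremal set $S^H$ contains $w$ and all
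earlier vertices, contrary to the choice of $S$.
\end{proof}

\section{Stable pairs}\label{s:stable}

We now pass to a subgraph of $G$ in which random faces are unlikely to fall into small sets.
The important feature of \eqref{eq:tensor} below is that the exponent $5/3$ does not depend on the number of faces.

\begin{lemma}\label{lem:stable}
There are non-empty sets $A_*\subset A$ and $B_*\subset B$ with the following properties.
Put $q:=q_r(A_*,B_*)$ and $\Theta:=N^2/(|A_*||B_*|)$, and let $V_v:=A_*$ for $v\in\Ev$ and $V_v:=B_*$ for $v\in\Od$.
Then
\begin{equation}\label{eq:gain}
(q\lambda)^r\geq\Theta^{3/8}.
\end{equation}
Further, let $x_1,\dots,x_b$ be independent uniform elements of $\Hom(A_*,B_*)$. For all sets $X_v\subset V_v$,
\begin{equation}\label{eq:sets}
\Prob\{x_1(v)\in X_v\mbox{ for all }v\}\leq\prod_v\big(|X_v|/|V_v|\big)^{5/8},
\end{equation}
and for all functions $g_v:V_v^b\to[0,\infty)$,
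\begin{equation}\label{eq:tensor}
\Exp\prod_vg_v\big(x_1(v),\dots,x_b(v)\big)\leq25^{2Mb}\prod_v\|g_v\|_{5/3}.
\end{equation}
The products are over the vertices of $Q_r$, and the norms refer to the uniform probability measures.
\end{lemma}
\begin{proof}
Let $(A_*,B_*)$ be a pair of non-empty sets $X\subset A$, $Y\subset B$ which maximizes
$$
\frac{h(X,Y)^{1/M}}{(|X||Y|)^{5/8}}=(|X||Y|)^{3/8}\,q_r(X,Y)^r.
$$
Comparison with $(A,B)$ gives \eqref{eq:gain}.

For \eqref{eq:sets} we may assume that all the $X_v$ are non-empty. Put $\xi_v:=|X_v|/|V_v|$.
By Theorem~\ref{thm:hatami} and the maximality of $(A_*,B_*)$, the number of homomorphisms mapping each $v$ into $X_v$ is at most
$$
\prod_{uv}h(X_u,X_v)^{1/(rM)}\leq h(A_*,B_*)\prod_{uv}(\xi_u\xi_v)^{5/(8r)}=h(A_*,B_*)\prod_v\xi_v^{5/8}.
$$

Next, let $b=1$, and normalize so that $\|g_v\|_{5/3}=1$ for all $v$. The set $\{g_v>s\}$ has density at most $\min(1,s^{-5/3})$ in $V_v$.
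Writing $g_v=\int_0^\infty{\bf 1}_{\{g_v>s\}}\,ds$ and applying \eqref{eq:sets}, we get
$$
\Exp\prod_vg_v(x_1(v))\leq\prod_v\int_0^\infty\min(1,s^{-25/24})\,ds=25^{2M}.
$$
For general $b$, apply this to $x_b$ with $x_1,\dots,x_{b-1}$ held fixed. Then apply the inductive hypothesis to the functions
$\tau\mapsto\|g_v(\tau,\cdot)\|_{5/3}$ on $V_v^{b-1}$, whose norms are $\|g_v\|_{5/3}$.
\end{proof}

\section{Embedding face by face}\label{s:faces}

In this section we prove Theorem~\ref{thm:main}. It is enough to find universal constants $n_0,\lambda_0$
such that $N=\lceil\lambda^{14n/15}\rceil$ suffices whenever $n\geq n_0$ and $\lambda\geq\lambda_0$.
Indeed, the case $\lambda<\lambda_0$ then follows with $C=\lambda_0^{14/15}$.
So we assume that $n$ and $\lambda$ are large and, for a contradiction, that $G$ contains no $Q_n$.

We write $s\lesssim t$ if $s\leq D^n\lambda^D\,t$ for a universal constant $D$.
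After increasing $n$ by less than $30$, we may assume that $n\equiv15\pmod{30}$, and we still have
$$
\lambda^{14n/15}\lesssim N\lesssim\lambda^{14n/15},\qquad N\leq\lambda^n.
$$
Put $r:=n/3$ and $b:=2n/3$, so that $r$ is an odd multiple of $5$. Note that the constant $\kappa=16^n\lambda$ of
Lemma~\ref{lem:degrees} satisfies $\kappa\lesssim1$, and that $N^{1/M}\lesssim1$.

Let $A_*,B_*,q,\Theta$ be given by Lemma~\ref{lem:stable}, and put $h:=h(A_*,B_*)$. By \eqref{eq:gain},
\begin{equation}\label{eq:theta}
(q\lambda)^n\geq\Theta^{9/8},\qquad\mbox{and hence}\qquad q\geq1/\lambda,\quad1\leq\Theta\leq\lambda^{8n/9}.
\end{equation}
Both $A_*$ and $B_*$ have size at least $N/\Theta\gtrsim\lambda^{2n/45}$, and in particular at least $\kappa\lambda^{10}$.

\medskip

{\bf Removing vertices of high degree.}
Let $B_\circ$ be the set of all $z\in B_*$ with
\begin{equation}\label{eq:nohub}
d_{A_*}(z)^n\leq16^n\kappa/|B_*|,
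\end{equation}
and define $A_\circ\subset A_*$ symmetrically. By Lemma~\ref{lem:degrees}, we have removed a proportion at most $16^{-n}$ from each of $A_*$ and $B_*$.
By \eqref{eq:sets}, a random element of $\Hom(A_*,B_*)$ uses a removed vertex with probability at most $2^r16^{-5n/8}<1/2$.
Hence $h_\circ:=h(A_\circ,B_\circ)\geq h/2$, and so $q_\circ:=q_r(A_\circ,B_\circ)\geq q/2$.

\medskip

{\bf The graph of faces.}
Let $\mathcal X:=\Hom(A_\circ,B_\circ)$ and $\mathcal Y:=\Hom(B_\circ,A_\circ)$; both sets have size $h_\circ$.
Call $x\in\mathcal X$ and $y\in\mathcal Y$ \emph{adjacent} if $x(v)y(v)$ is an edge of $G$ for every vertex $v$ of $Q_r$.
Adjacent pairs are homomorphisms of $Q_{r+1}$, so by \eqref{eq:mono} their proportion $\delta$ among all pairs satisfies
$$
\delta=\frac{q_{r+1}(A_\circ,B_\circ)^{2(r+1)M}}{q_\circ^{2rM}}\geq(q/2)^{2M}.
$$
Let $Z_j$ be the number of sequences $(y_1,y_2,y_3;x_1,\dots,x_j)\in\mathcal Y^3\times\mathcal X^j$ in which each of $y_1,y_2,y_3$
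is adjacent to each of $x_1,\dots,x_j$. Two applications of Jensen's inequality give
\begin{equation}\label{eq:jensen}
Z_j\geq h_\circ^{\,j+3}\delta^{3j}.
\end{equation}
From now on, $(y_1,y_2,y_3;x_1,\dots,x_b)$ is chosen uniformly among the $Z_b$ sequences with $j=b$.

This sequence can be viewed as a uniformly random homomorphism from $Q_r$ to an auxiliary bipartite graph $\Gamma$.
The vertices of $\Gamma$ are the homomorphisms $K_{3,b}\to G[A_\circ,B_\circ]$. Its two parts correspond to the two ways of matching the parts of $K_{3,b}$
with $A_\circ$ and $B_\circ$, and adjacency is defined coordinatewise. So the results of Section~\ref{s:refl} apply.

The following proposition is the heart of the proof.

\begin{prop}\label{prop:key}
We have
$$
\Prob\{y_1,y_2,y_3\mbox{ coincide on }\Ev\}^{1/M}\lesssim\lambda^{-n/25},
$$
and the same holds for $\Od$.
\end{prop}
\begin{proof}
The setting is symmetric in $A$ and $B$, so it suffices to treat $\Ev$.
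Let $Z'$ be the number of sequences in which $y_1,y_2,y_3$ coincide on $\Ev$.

\medskip

{\bf A lower bound for $Z_b$.}
By \eqref{eq:jensen}, the identity $3r+6b=5n$, and \eqref{eq:theta},
\begin{equation}\label{eq:lower}
(Z_b/h^b)^{1/M}\gtrsim\big(|A_*||B_*|\big)^3q^{5n}\geq N^6\lambda^{-5n}\Theta^{21/8}\gtrsim\lambda^{3n/5}\Theta^{21/8}.
\end{equation}

\medskip

{\bf Summing over the faces $x_i$.}
To bound $Z'$, first fix the common values $z_v\in B_\circ$, $v\in\Ev$, of $y_1,y_2,y_3$.
For $v\in\Ev$, each $x_i(v)$ must be adjacent to $z_v$. For $w\in\Od$, each of $y_1(w),y_2(w),y_3(w)$ must be a common neighbor of
$x_1(w),\dots,x_b(w)$ and of the $r$--tuple $z^w:=(z_v)_{v\sim w}$.
We enlarge $\mathcal X$ to $\Hom(A_*,B_*)$ and apply \eqref{eq:tensor} to the functions
$$
g_v(\xi):={\bf 1}_{\{z_v\in\CN(\xi)\}}\quad(v\in\Ev),\qquad g_w(\xi):=|\CN(\xi,z^w)|^3\quad(w\in\Od).
$$
For $\zeta\in B_*^r$, put $F(\zeta):=\Exp\,|\CN(\xi,\zeta)|^5$, where $\xi$ is uniform in $B_*^b$. We obtain
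$$
Z'\leq h^b\,25^{2Mb}\sum_{z\in B_\circ^{\Ev}}\;\prod_{v\in\Ev}d_{A_*}(z_v)^{3b/5}\prod_{w\in\Od}F(z^w)^{3/5}.
$$
Since $3b/5=2n/5$, condition \eqref{eq:nohub} gives $d_{A_*}(z_v)^{3b/5}\lesssim|B_*|^{-2/5}$.
Insert this bound, extend the sum to $B_*^{\Ev}$, and apply Lemma~\ref{lem:finner}; each $z_v$ occurs in $r$ of the tuples $z^w$.
With $j:=3r/5$ and $\zeta$ uniform in $B_*^r$, this yields
\begin{equation}\label{eq:upper}
(Z'/h^b)^{1/M}\lesssim|B_*|^{3/5}\,\big(\Exp\,F(\zeta)^j\big)^{1/r}.
\end{equation}

\medskip

{\bf The moment of $F$.}
Write $d:=d_{B_*}$. Expanding the powers, we get
\begin{equation}\label{eq:expand}
\Exp\,F(\zeta)^j=\sum_{\tau_1,\dots,\tau_j\in A^5}d(\tau_1,\dots,\tau_j)^r\prod_{i=1}^jd(\tau_i)^b.
\end{equation}
Consider first the terms in which $\tau_1,\dots,\tau_j$ together have at least $\kappa$ common neighbors in $B_*$.
List their $5j$ entries in order. The term is then a product of $5j$ factors. The factor of an entry $a$ of $\tau_i$ is $d_X(a)^bd_{X'}(a)^r$,
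where $X$ is the common neighborhood in $B_*$ of the earlier entries of $\tau_i$, and $X'$ is that of all earlier entries.
Both sets have size at least $\kappa$. As $b+r=n$, H\"older's inequality and Lemma~\ref{lem:degrees} give
$$
\sum_{a\in A}d_X(a)^bd_{X'}(a)^r\leq\kappa.
$$
Summing over the entries from the last to the first, we see that these terms contribute at most $\kappa^{5j}$.

The remaining terms of \eqref{eq:expand} contribute at most
$$
\big(\kappa/|B_*|\big)^r\Big(\sum_{\tau\in A^5}d(\tau)^b\Big)^j.
$$
We split the inner sum in the same way. If $|X|\geq\kappa$, then $\sum_ad_X(a)^b\leq N^{1/3}\kappa^{2/3}$ by H\"older's inequality
and Lemma~\ref{lem:degrees}. Since $|B_*|\geq\kappa\lambda^{10}$ and $N\leq\lambda^n$, it follows that
$$
\sum_{\tau\in A^5}d(\tau)^b\leq\big(N^{1/3}\kappa^{2/3}\big)^5+N^5\big(\kappa/|B_*|\big)^b\lesssim N^{5/3}.
$$
As $j/r=3/5$, we conclude that $(\Exp\,F(\zeta)^j)^{1/r}\lesssim1+N/|B_*|\lesssim N/|B_*|$.

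\medskip

Now \eqref{eq:upper} and the inequality $N/|B_*|\leq\Theta$ give
$$
(Z'/h^b)^{1/M}\lesssim N^{3/5}\Theta^{2/5}\lesssim\lambda^{14n/25}\Theta^{2/5}.
$$
Dividing by \eqref{eq:lower}, we get $(Z'/Z_b)^{1/M}\lesssim\lambda^{-n/25}$.
\end{proof}

\begin{cor}\label{cor:local}
Let $u,v$ be vertices of $Q_r$. Each of the following events has probability at most $2^{-20n}$:
\begin{itemize}
\item[(a)] $y_1(v)=y_2(v)=y_3(v)$;
\item[(b)] $y_1(u)=y_1(v)$, if $u\neq v$;
\item[(c)] $x_1(u)=x_2(v)$;
\item[(d)] $x_1(u)=x_1(v)$, if $u\neq v$.
\end{itemize}
\end{cor}
\begin{proof}
Since $n$ and $\lambda$ are large, it suffices to show that each probability is $\lesssim\lambda^{-n/75}$.
The events (b)--(d) are impossible when $u$ and $v$ have different parities. So by symmetry we may assume that $u,v\in\Ev$.

Part (a) follows from Lemma~\ref{lem:one} and Proposition~\ref{prop:key}.

For (b), note that $y_1,y_2,y_3$ are i.i.d.\ given $x_1,\dots,x_b$. For $z\in B$, let $\pi_z$ be the conditional probability that
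$y_1$ is identically $z$ on $\Ev$. By H\"older's inequality,
\begin{align*}
\Prob\{y_1\mbox{ is constant on }\Ev\}=\sum_z\Exp\,\pi_z&\leq N^{2/3}\Big(\sum_z\Exp\,\pi_z^3\Big)^{1/3}\\
&\leq N^{2/3}\,\Prob\{y_1,y_2,y_3\mbox{ coincide on }\Ev\}^{1/3}.
\end{align*}
Now apply Lemma~\ref{lem:two} and Proposition~\ref{prop:key}.

For (c) and (d), observe that $Z_j$ is the sum, over the triples in $\mathcal Y^3$, of the $j$--th power of their number of common neighbors in $\mathcal X$.
So the sequence $(Z_j)$ is log-convex, and \eqref{eq:jensen} gives, for every $j\geq1$,
$$
(Z_j/Z_{j-1})^{1/M}\geq(Z_1/Z_0)^{1/M}\geq(h_\circ\delta^3)^{1/M}\gtrsim|A_*||B_*|\,q^r.
$$
At most $Z_{b-2}(|A_*||B_*|^2)^M$ sequences have $x_1=x_2$ on $\Ev$, and at most $Z_{b-1}N|B_*|^M$ have $x_1$ constant on $\Ev$.
By Lemmas~\ref{lem:one} and~\ref{lem:two} and by \eqref{eq:theta}, the event (c) with $u=v$ and the event (d) therefore have probability
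$$
\lesssim\frac1{|A_*|\,q^{2r}}\leq\frac{\Theta^{1/4}\lambda^{2n/3}}N\lesssim\lambda^{(2/9+2/3-14/15)n}=\lambda^{-2n/45}.
$$
Finally, $x_1$ and $x_2$ are i.i.d.\ given $y_1,y_2,y_3$, so that
$$
2\,\Prob\{x_1(u)=x_2(v)\}\leq\Prob\{x_1(u)=x_2(u)\}+\Prob\{x_1(v)=x_2(v)\}.
$$
This gives (c) in general.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a $b$--tuple of elements of $\mathcal X$ \emph{good} if it has a common neighbor in $\mathcal Y$, and a uniformly random common neighbor $y$ satisfies
$$
\Prob\{y\mbox{ is injective}\}\geq\frac12,\qquad\Prob\{y(v)=z\}\leq8^{-n}\quad\mbox{for all $v$ and $z$}.
$$
Given $x_1,\dots,x_b$, the faces $y_1,y_2,y_3$ are independent uniform common neighbors of this tuple.
By parts (a) and (b) of Corollary~\ref{cor:local} and Markov's inequality, $(x_1,\dots,x_b)$ fails to be good with probability at most
$$
\big(2\cdot4^r+2^r\cdot8^{3n}\big)\,2^{-20n}\leq2^{-10n}.
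$$

Sample $(y_1,y_2,y_3)$ from its marginal distribution. Then assign to each even vertex of $Q_b$ an independent uniform common neighbor of this triple
in $\mathcal X$. The faces assigned to the $b$ neighbors of an odd vertex are distributed as $(x_1,\dots,x_b)$, and any two assigned faces are
distributed as $(x_1,x_2)$. We take a union bound over the odd vertices of $Q_b$ and, using parts (c) and (d) of Corollary~\ref{cor:local},
over at most $4^n$ pairs of vertices of $Q_n$. With positive probability, the assigned faces are injective and have pairwise disjoint images,
and the neighbors of every odd vertex of $Q_b$ receive a good tuple. Fix such an assignment.

Now treat the odd vertices of $Q_b$ one at a time. At each step, fewer than $2^n$ vertices of $G$ have been used.
A random common neighbor $y$ of the relevant good tuple meets one of them with probability at most $2^r2^n8^{-n}<1/2$.
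So some common neighbor is injective and avoids all used vertices, and we assign it to the odd vertex.
The result is a copy of $Q_b\,\square\,Q_r=Q_n$ in $G$, a contradiction.
\end{proof}

\section{Cells and hidden tuples}\label{s:cells}

We turn to Theorem~\ref{thm:second}. The only property of the cube that we use, apart from its order and degree, is given by the next lemma.
Its proof uses ball carving in a random order, a method familiar from \cite{CKR}.

\begin{lemma}\label{lem:cells}
Let $\delta>0$ and let $n$ be large. The odd vertices of $Q_n$ can be partitioned into \emph{cells} of size at most $2^{\delta n}$
so that the neighbors of every even vertex lie in at most $K=\lfloor n^{0.6}\rfloor$ cells.
\end{lemma}
\begin{proof}
Fix $\alpha\in(0,1/2)$ such that Hamming balls of radius $\alpha n$ have size at most $2^{\delta n}$, and let $R\in[\alpha n/2,\alpha n]$ be an even integer.
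Take an infinite sequence of independent uniform odd vertices, called \emph{centers}.
Assign each odd vertex to the first center within distance $R$ of it. This defines the cells.

Fix an even vertex $u$. Only centers within distance $R+1$ of $u$ can receive a neighbor of $u$; call them \emph{relevant}.
A center at distance at most $R-1$ from $u$ is within distance $R$ of all its neighbors.
A center at distance $R+1$ is within distance $R$ of a uniformly random set of $R+1$ of them.
Put $s:=\lfloor K/2\rfloor$. The probability that some $s$ neighbors of $u$ are still unassigned after the first $s$ relevant centers is at most
$$
n^s(1-\alpha/2)^{s^2}=o(2^{-n}).
$$
Outside this event, the neighbors of $u$ lie in at most $2s\leq K$ cells. A union bound over $u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
After renaming $\varepsilon$, we may assume that $\varepsilon\leq1/10$ and $N=\lceil\lambda^{(1+4\varepsilon)n}\rceil$, where $\lambda\geq3$.
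Take $K,T,W$ from Lemma~\ref{lem:tuples}, and take the cells from Lemma~\ref{lem:cells} with $\delta:=\varepsilon/4$.
For an even vertex $u$ of $Q_n$, let $\mathcal C(u)$ be the set of cells containing a neighbor of $u$. We enlarge it to size exactly $K$
by adding empty cells which are used for no other vertex.

Partition $A$ at random into $2^{n-1}$ classes $A_u$ indexed by the even vertices. We have $2^{1-n}p^{2KT}N\geq1.4^n$, whereas there are only $2^{O(n^2)}$
sequences of at most $KT$ vertices of $B$. By Chernoff's inequality, we can therefore fix the partition so that
\begin{equation}\label{eq:split}
\tfrac23\,2^{1-n}|L|\leq|L\cap A_u|\leq\tfrac43\,2^{1-n}|L|
\end{equation}
for every $u$ and every common neighborhood $L$ of such a sequence with $|L|\geq p^{2KT}N$.

\medskip

{\bf Embedding the even vertices.}
Give each cell $C$ an independent uniform tuple $y_C\in W^T$.
Let $L_u$ be the common neighborhood of all the tuples $y_C$ with $C\in\mathcal C(u)$, and let $L_u^C$ be defined in the same way with $y_C$ omitted.
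Call $u$ \emph{sound} if
$$
|L_u|\geq p^{2KT}N\qquad\mbox{and}\qquad|L_u|\geq p^{(1+\varepsilon)T}|L_u^C|\quad\mbox{for all }C\in\mathcal C(u).
$$
By Lemma~\ref{lem:tuples}, all even vertices are sound with probability $1-o(1)$.
For each sound $u$, choose $f(u)$ uniformly from $L_u\cap A_u$, using an independent random seed. These images are automatically distinct.

\medskip

{\bf A measure on each common neighborhood.}
Fix an odd vertex $v$, lying in a cell $C$, and condition on all tuples other than $y_C$.
For $y\in W^T$ and a sequence $x=(x_u)_{u\sim v}$, let $\ell(y,x)$ be the probability, given $y_C=y$, that every neighbor $u$ of $v$ is sound and has $f(u)=x_u$.
Let $m(x)$ be the average of $\ell(y,x)$ over $y\in W^T$.
Let $Q$ be the uniform distribution on $\prod_{u\sim v}(L_u^C\cap A_u)$, which does not depend on $y_C$.
(If this product is empty, then some neighbor of $v$ is never sound, and we put $Q:=0$.) By \eqref{eq:split},
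$$
\ell(y,x)\leq\big(2\lambda^{(1+\varepsilon)T}\big)^n\,Q(x).
$$
Call $v$ \emph{successful} if its neighbors are sound and $x=(f(u))_{u\sim v}$ satisfies $m(x)\geq8^{-n}Q(x)$.
The probability that the neighbors are sound but $v$ is not successful is at most $8^{-n}$.
Thus all odd vertices are successful with probability $1-o(1)$.

For a successful $v$, consider the posterior distribution
$$
\rho_v(y):=\frac{\ell(y,x)}{|W|^T\,m(x)}\leq\frac{16^n\lambda^{(1+\varepsilon)nT}}{|W|^T}\qquad(y\in W^T).
$$
Let $\mu_v$ be the distribution of a uniformly chosen entry of a tuple drawn from $\rho_v$. It is supported on $W\cap\CN(x)$.
Call $z\in W$ \emph{heavy} if $\mu_v(z)>\lambda^{(1+3\varepsilon)n}/|W|$. The heavy vertices form a proportion at most $\lambda^{-(1+3\varepsilon)n}$ of $W$.
So the tuples with at least $(1-\varepsilon)T$ heavy entries have $\rho_v$--measure at most
$$
2^T\lambda^{-(1+3\varepsilon)(1-\varepsilon)nT}\cdot16^n\lambda^{(1+\varepsilon)nT}\leq2^T16^n\lambda^{-0.7\varepsilon nT}=o(1).
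$$
Hence the restriction $\nu_v$ of $\mu_v$ to the non-heavy vertices has total mass at least $\varepsilon/2$.
If $v$ is not successful, put $\nu_v:=0$. For every $z\in W$,
\begin{equation}\label{eq:nu}
\nu_v(z)\leq\lambda^{-\varepsilon n/2}\qquad\mbox{and}\qquad\Exp\,\nu_v(z)\leq1/|W|.
\end{equation}
The first bound holds because $|W|\geq\lambda^{(1+4\varepsilon)n-o(n)}$. The second holds because, for every $y\in W^T$,
$$
\Exp\big[\rho_v(y)\,{\bf 1}_{\{v\text{ is successful}\}}\big]\leq\sum_x\frac{\ell(y,x)}{|W|^T}\leq\frac1{|W|^T}.
$$

\medskip

{\bf Embedding the odd vertices.}
The measure $\nu_v$ is a function of at most $nK$ tuples and $n$ seeds. Each of these is used by at most $n^22^{\delta n}$ odd vertices.
So $\nu_v$ shares a variable with at most $D:=2n^3K2^{\delta n}$ of the measures $\nu_{v'}$.

Fix $z\in W$, and put $S_z:=\sum_v\nu_v(z)$ and $j:=\lceil10/\varepsilon\rceil$.
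Given $v_1,\dots,v_i$ with $i<j$, all but at most $jD$ of the $\nu_v$ are independent of $(\nu_{v_1},\dots,\nu_{v_i})$.
We use the second bound in \eqref{eq:nu} for the independent ones and the first bound for the rest. By induction on $i$,
$$
\Exp\,S_z^j\leq\big(2^n/|W|+jD\lambda^{-\varepsilon n/2}\big)^j\leq\lambda^{-\varepsilon nj/5}\leq\lambda^{-2n}.
$$
Since $N=o(\lambda^{2n})$, Markov's inequality shows that, with probability $1-o(1)$, we have $S_z\leq\varepsilon/2$ for all $z\in W$.

Fix an outcome in which this holds and all odd vertices are successful. For every set $U$ of odd vertices,
$$
\frac\varepsilon2\,|U|\leq\sum_{v\in U}\sum_z\nu_v(z)\leq\frac\varepsilon2\,\Big|\bigcup_{v\in U}\operatorname{supp}\nu_v\Big|.
$$
By Hall's theorem, the supports of the $\nu_v$ have a system of distinct representatives. These extend $f$ to an embedding of $Q_n$ into $G$.
\end{proof}

\begin{Remark}[The correct base]
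The known lower bounds suggest that $r_k(Q_n)=\max(2,\sqrt k)^{\,n+o(n)}$ for every fixed $k\geq 2$, and we leave this as an open question.
A first step would be to show that the base is smaller than $k$ for every $k\geq3$.
Our two arguments do not combine directly to give this, because the random faces produced by the cell construction
need not satisfy the inequalities of Section~\ref{s:refl}.
\end{Remark}

\end{document}
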